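\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{defi}{\par\medskip\noindent{\sc Definition}. }{\par\medskip}
\newenvironment{remks}{\par\medskip\noindent{\sc Remarks}. }{\par\medskip}
\newenvironment{ques}{\par\medskip\noindent{\sc Question}. }{\par\medskip}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cm{\mathcal{M}}
\def\cq{\mathcal{Q}}
\def\ct{\mathcal{T}}
\def\ch{\mathcal{H}}
\def\cb{\mathcal{B}}
\def\eps{\varepsilon}

\begin{document}

\title[Aubry-Mather sets and horseshoes]{Which Aubry-Mather sets lie in horseshoes?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnaud proved that, for a generic exact symplectic twist map, the Aubry-Mather sets whose rotation number belongs to some open and dense set lie in horseshoes. We study the other rotation numbers. For a $C^1$-generic map there is no exception: all the minimizing orbits with rotation number in any given compact interval lie in a single hyperbolic horseshoe. For a $C^k$-generic map, $2\le k\le\infty$, and outside a set of rotation numbers of Hausdorff dimension at most $1/2$, every irrational maximal Aubry-Mather set is either an invariant curve or a hyperbolic Cantor set with one orbit of gaps that lies in a horseshoe. Finally we build a $C^\infty$ twist map with an Aubry-Mather Cantor set that lies in no horseshoe, which answers a question of Fathi.
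\end{abstract}

\maketitle

\section{Introduction and Main Results.}

When an invariant curve of a twist map breaks, an invariant Cantor set remains. One expects this set to be hyperbolic, and hence to be a small part of a horseshoe. This is known for large nonlinearities \cite{Go,VT}. We ask how often it is true in general.

\begin{defi}
For $k\in\{1,2,\dots,\infty\}$, let $\ct^k$ be the set of $C^{k+1}$ functions $h:\R^2\to\R$ such that $h(x+1,x'+1)=h(x,x')$ and $\sup\partial_1\partial_2h<0$. Such an $h$ generates a $C^k$ exact symplectic twist map $f$ of $\T\times\R$, given by
$$f(x,-\partial_1h(x,x'))=(x',\partial_2h(x,x')).$$
With the topology of uniform convergence of the derivatives of order at most $k+1$, $\ct^k$ is a Baire space.

A sequence $(x_n)_{n\in\Z}$ is {\em minimizing} if each of its finite segments minimizes the action $\sum h(x_n,x_{n+1})$ with fixed ends. For $I\subset\R$, we denote by $\cm_I=\cm_I(h)$ the union of the orbits of $f$ given by the minimizing sequences with rotation number in $I$. For irrational $\omega$, $\cm_\omega$ is the maximal Aubry-Mather set with rotation number $\omega$.
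\end{defi}

As in \cite{Ar}, a {\em horseshoe} for $f$ is an invariant set on which $f$ is topologically conjugate to a non-trivial transitive subshift of finite type. Hyperbolic always means uniformly hyperbolic. The closest earlier results are the following.
\begin{itemize}
\item Le Calvez \cite{LeC} proved that for a generic twist map, $\cm_\omega$ is hyperbolic for $\omega$ in an open and dense set. Arnaud \cite{Ar} showed that, for an open and dense set of $\omega$, the Aubry-Mather sets lie in horseshoes, without conjugate points, for some iterates of $f$. In both cases the set is a union of small neighbourhoods of the rational numbers. This gives no information on a prescribed irrational number, nor on the measure of the remaining set.
\item Contreras, Figalli and Rifford \cite{CFR} proved the generic hyperbolicity of the Aubry set of a Tonelli Hamiltonian on a surface. Their theorem concerns one cohomology class and $C^2$-small potentials, which corresponds to $k=1$.
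\item In recent preprints, Wang \cite{W1,W2} built $C^\infty$ twist maps with a Denjoy invariant curve, and with a non-hyperbolic Aubry-Mather Cantor set. His construction uses two orbits of gaps.
\end{itemize}
Fathi asked whether every Aubry-Mather Cantor set lies in a horseshoe, possibly a non-hyperbolic one (see \cite{Ar}).

We first reduce the search for horseshoes to hyperbolicity. No iterate of $f$ is needed.

\begin{proposition}\label{Phs}
Let $h\in\ct^1$ and let $I$ be a compact interval, possibly a point, such that $\cm_I$ is hyperbolic. Then every neighbourhood of $\cm_I$ contains a hyperbolic horseshoe for $f$ that has no conjugate points and contains $\cm_{I'}$ for some neighbourhood $I'$ of $I$.
\end{proposition}

In class $C^1$ we reach all the rotation numbers.

\begin{theorem}\label{TC1}
For every compact interval $I$, the set of $h\in\ct^1$ such that $\cm_I(h)$ is hyperbolic is open and dense in $\ct^1$.
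\end{theorem}

\begin{cor}\label{CC1}
For $h$ in a dense $G_\delta$ subset of $\ct^1$ and for every compact interval $I$, the set $\cm_I(h)$ is contained in a single hyperbolic horseshoe for $f$ without conjugate points.
\end{cor}

In high regularity KAM curves persist, and a curve is never contained in a horseshoe. So the statement has to be an alternative.

\begin{defi}
An irrational number $\omega$ is {\em exceptional} for $h$ if $\cm_\omega(h)$ is neither an invariant curve nor a hyperbolic minimal Cantor set with exactly one orbit of gaps.
\end{defi}

\begin{theorem}\label{TCk}
Let $2\le k\le\infty$. Let $E\subset\R$ be a countable union of compact sets with $\dim_HE<1/2$, for example any countable set. For $h$ in a dense $G_\delta$ subset of $\ct^k$, the set of exceptional numbers has Hausdorff dimension at most $1/2$ and does not meet $E$.

In particular, for such an $h$ and for Lebesgue almost every $\omega$, either $\cm_\omega$ is an invariant curve or it lies in a hyperbolic horseshoe for $f$ without conjugate points.
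\end{theorem}

This is deduced from a statement on explicit one-parameter families. We write $\pi_1:\T\times\R\to\T$ for the first projection.

\begin{theorem}\label{Tfam}
Let $h\in\ct^2$, let $G\subset\T$ be a closed arc, and let $V\in C^3(\T)$ satisfy $V'>0$ on the closure of $\T\setminus G$. Put $h_t(x,x')=h(x,x')-tV(x)$. Let $X_t$ be the set of numbers $\omega$ that are exceptional for $h_t$ and satisfy $\pi_1(\cm_\omega(h_t))\cap G=\emptyset$. Let $E\subset\R$ satisfy $\dim_HE<1/2$. Then for Lebesgue almost every $t$,
\begin{itemize}
\item $\dim_HX_t\le1/2$;
\item $X_t\cap E=\emptyset$;
\item every $\omega\in X_t$ has irrationality exponent at most $3$.
\end{itemize}
\end{theorem}

Without genericity, the answer to Fathi's question is negative.

\begin{theorem}\label{Tex}
Let $\omega=[0;3,4,6,8,10,\dots]$. There exists $V\in C^\infty(\T)$ such that, for $h(x,x')=\frac12(x'-x)^2+V(x)$, the set $\cm_\omega$ is a minimal Cantor set with infinitely many orbits of gaps. It is contained in no horseshoe of any iterate of $f$.
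\end{theorem}

\begin{remks}
\begin{itemize}
\item It is observed in \cite{Ar} that infinitely many orbits of gaps are an obstruction, and that Herman's Denjoy curves \cite{He} give weak Denjoy sub-systems outside all horseshoes in class $C^1$ or $C^2$. Theorem \ref{Tex} also answers the non-generic form of the second question of \cite{Ar}, which asks about higher differentiability.
\item The perturbation used for Theorem \ref{TC1} is a small scale, smoothed version of Aubry's piecewise parabolic potential \cite{Au}. That strong concavity excludes minimizing orbits goes back to the non-existence criteria of Herman \cite{He} and Mather \cite{Ma}.
\item Theorem \ref{Tfam} uses the almost everywhere regularity of a monotone function of the parameter, in the spirit of Ma\~n\'e's uniqueness argument \cite{Mn}. The main new step is Proposition \ref{Pmain}, where one periodic orbit controls a whole Farey interval of rotation numbers.
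\item For Theorem \ref{Tex} we borrow from Wang \cite{W1,W2} the idea of taking gap lengths from exponentials of Birkhoff sums of a step function, with cut-offs at well chosen times. We need this at infinitely many phases, and our proof does not rely on his results.
\end{itemize}
\end{remks}

For $k\ge2$, our result falls short of the exact analogue of Theorem \ref{TC1}. We have not been able to settle the following.

\begin{ques}
For $k\ge2$, is the set of exceptional numbers empty for a generic $h\in\ct^k$?
\end{ques}

\subsection{Notations}
We identify a minimizing sequence $x$, modulo the addition of an integer, with $(x_0,x_1)\in\R^2/\Z(1,1)$ and with the corresponding point of $\T\times\R$. Sequences are compared term by term. The {\em translates} of $x$ are the sequences $(x_{n+m}+p)_n$ with $m,p\in\Z$. We use the following facts from \cite{Ba}.
\begin{enumerate}
\item[(a)] A minimizing sequence has a rotation number $\rho(x)$, which is continuous in $x$ and takes all real values. We have $|x_{n+m}-x_n-m\rho(x)|<1$.
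\item[(b)] For $m\geq1$ and $p\in\Z$, the sign ($+$, $0$ or $-$) of $x_{n+m}-x_n-p$ does not depend on $n$. It is the sign of $m\rho(x)-p$ when this number is not zero.
\item[(c)] For irrational $\omega$, the set $\cm_\omega$ is totally ordered. It contains a unique minimal set, a curve or a Denjoy Cantor set, which is the $\alpha$- and $\omega$-limit set of each of its orbits.
\item[(d)] For rational $\omega$, the set $\cm_\omega$ is the union of two compact totally ordered sets. It consists of periodic orbits, of which there is at least one, and of heteroclinic orbits between adjacent periodic ones. Adjacent periodic sequences are connected in both directions.
\end{enumerate}
By (a), $\cm_I$ is compact when $I$ is. It is also {\em upper semi-continuous} in $(h,I)$: if $h_j\to h$ uniformly and $I_j\to I$, then any $x^j\in\cm_{I_j}(h_j)$ have a subsequence that converges to a point of $\cm_I(h)$.

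When a compact interval $I$ of rotation numbers is fixed, $\Lambda$ denotes a bound for the second derivatives of $h$ on the band $|x'-x|\le\max_I|\omega|+4$. For an integer $L\geq1$, we put $\chi^L_n=(1-|n|/L)^+$.

\section{Proof of Proposition \ref{Phs}}

\subsection{Jacobi fields}
The orbits of $f$ are the solutions of
$$\mathcal E(x)_n:=\partial_2h(x_{n-1},x_n)+\partial_1h(x_n,x_{n+1})=0.$$
The derivative of $\mathcal E$ at $x$ is a symmetric matrix $H_x$ of the form
$$(H\xi)_n=-b_{n-1}\xi_{n-1}+a_n\xi_n-b_n\xi_{n+1},\qquad 0<b_n\le\Lambda.$$
A {\em Jacobi field} is a solution of $H_x\xi=0$. For finitely supported $\xi$, put $\cq_x(\xi)=\langle H_x\xi,\xi\rangle$. This form is non-negative when $x$ is minimizing. For any matrix $H$ as above, any $\xi$ and any finitely supported $\chi$, expanding both sides gives the classical identity
\begin{equation}\label{Eloc}
\langle H(\chi\xi),\chi\xi\rangle=\sum_n\chi_n^2\xi_n(H\xi)_n+\sum_nb_n\xi_n\xi_{n+1}(\chi_{n+1}-\chi_n)^2.
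\end{equation}
Let $\cb$ be the compact set of those $x\in\cm_I$ that have a Jacobi field with $\xi_0=\|\xi\|_\infty=1$. For such a field, \eqref{Eloc} gives
\begin{equation}\label{Etent}
\cq_x(\chi^L\xi)\le2\Lambda/L.
\end{equation}

The next lemma is a form of the phonon gap criterion of \cite{AMB}.

\begin{lemma}\label{Lhyp}
For a compact interval $I$, the following are equivalent:
\begin{enumerate}
\item $\cm_I$ is hyperbolic;
\item no $x\in\cm_I$ has a non-zero bounded Jacobi field;
\item $\cb=\emptyset$;
\item there is $c>0$ such that $\cq_x(\xi)\ge c\|\xi\|_\infty^2$ for all $x\in\cm_I$ and all finitely supported $\xi$.
\end{enumerate}
Moreover, these conditions are open in $(h,I)$.
\end{lemma}

\begin{proof}
A continuous $SL(2,\R)$ cocycle over a homeomorphism of a compact metric space is hyperbolic if and only if no non-zero vector has a bounded full orbit \cite[Theorem 1.2]{DFLY}. Bounded orbits of $Df$ correspond to bounded Jacobi fields, so (1) and (2) are equivalent. Shifting a bounded field to indices where it approaches its supremum, and taking a limit, shows that (2) and (3) are equivalent.

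By \eqref{Etent}, (4) implies (3). If (4) fails, there are $x^j$ and $\xi^j$ with $\xi^j_0=\|\xi^j\|_\infty=1$ and $\cq_{x^j}(\xi^j)\to0$. Since $H_{x^j}\ge0$, we have $\|H_{x^j}\xi^j\|_2^2\le\|H_{x^j}\|\,\cq_{x^j}(\xi^j)\to0$. So a limit of the $x^j$ lies in $\cb$.

Finally, (3) is open by upper semi-continuity.
\end{proof}

\subsection{Arcs of minimizing orbits}
\begin{defi}
Let $0<\eps\le1$. An {\em $\eps$-arc} of $\cm_I$ is a non-decreasing family $x(s)$, $s_0\le s\le s_0+\eps$, of minimizing sequences with rotation number in $I$, such that $x_0(s)=s$.

A point $x\in\cm_I$ is {\em $(\eta,R)$-soft} if there is $\zeta$ supported in $[-R,R]$ with $\zeta_0=1$, $\|\zeta\|_2^2\le R$ and $\cq_x(\zeta)<\eta$. This is an open condition on $x$.
\end{defi}

\begin{lemma}\label{Larc}
\begin{enumerate}
\item Given $\eps,\eta>0$, there is $R$ with the following property. For every $\eps$-arc of $\cm_I$, there is an interior parameter $s$ at which all the functions $x_n(\cdot)$ are continuous and $x(s)$ is $(\eta,R)$-soft.
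\item If $\cm_I$ contains no arc, then it is totally disconnected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) All the $x(s)$ have the same rotation number. By (a), each monotone function $x_n(\cdot)$ increases by at most $3$. For almost every $s$ all the derivatives $\xi_n=x_n'(s)\geq0$ exist, and they form a Jacobi field with $\xi_0=1$. As $\int\xi_n\,ds\le3$, for any given $L$ we can choose such an interior $s$ with $\sum_{|n|\le L}\xi_n\le9L/\eps$.

At least $L/2$ of the pairs $(n,n+1)$ in $[0,L]$ then satisfy $\xi_n+\xi_{n+1}\le36/\eps$. Let $\chi$ decrease from $\chi_0=1$ to $\chi_L=0$ by equal steps made on these pairs only, and define it similarly on $[-L,0]$. By \eqref{Eloc}, $\zeta=\chi\xi$ satisfies $\cq_{x(s)}(\zeta)\le4\Lambda(18/\eps)^2/L$. Choose $L$ so that this is less than $\eta$, and take $R\ge(9L/\eps)^2$.

(2) By (c) and (d), each $\cm_\omega$ is the union of at most two compact sets, each of which projects homeomorphically onto a nowhere dense subset of $\T$. So $\cm_\omega$ is totally disconnected and $\pi_1(\cm_\omega)\neq\T$. It remains to see that $\rho$ is constant on every connected set $C\subset\cm_I$.

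Otherwise, take $\omega$ in the interior of $\rho(C)$ and $g\notin\pi_1(\cm_\omega)$. Choose $\omega'<\omega<\omega''$ in $\rho(C)$ with $g\notin\pi_1(\cm_{[\omega',\omega'']})$. The function $D(x)=\lfloor x_n-g\rfloor-\lfloor x_0-g\rfloor$ is locally constant on $\cm_{[\omega',\omega'']}$, and $|D-n\rho|<2$. For large $n$, the set
$$\{\rho<\omega'\}\cup\{\omega'\le\rho\le\omega'',\ D\le n\omega\}$$
is therefore open and closed in $\cm_I$. It contains $\cm_{\omega'}$ and misses $\cm_{\omega''}$, a contradiction.
\end{proof}

\subsection{Construction of the horseshoe}
Assume that $X=\cm_I$ is hyperbolic. By Lemma \ref{Lhyp}(4) and Lemma \ref{Larc}, $X$ is totally disconnected.

The set $X$ is also chain transitive. Indeed, each $\cm_\omega\subset X$ is chain transitive by (c) and (d), because for rational $\omega$ it has finitely many periodic orbits by hyperbolicity. For $\gamma>0$, the classes of points joined in both directions by $\gamma$-chains of $X$ are open in $X$. So they are compact and finite in number. Each $\cm_\omega$ lies in one class, so the images of the classes by $\rho$ form a finite partition of $I$ into compact sets. Hence there is only one class.

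We now follow the standard argument for zero-dimensional hyperbolic sets \cite{An}. Cover $X$ by the interiors of small disjoint compact sets $U_1,\dots,U_r$. The maximal invariant set $Y$ in $\bigcup U_i$ is hyperbolic, and we may assume that the diameters of the $U_i$ are less than an expansivity constant of $Y$. The itinerary map $\iota:Y\to\{1,\dots,r\}^\Z$ is then a homeomorphism onto its image. Let $\Sigma_n$ be the subshift of finite type defined by the words of length $2n+1$ of $\iota(X)$. It is transitive, because $X$ is chain transitive.

For $s\in\Sigma_n$, choose points $z_m\in X$ whose itineraries agree with $(s_{m+l})_l$ for $|l|\le n$. They form a $\gamma_n$-pseudo-orbit, where $\gamma_n\to0$. For large $n$, the shadowing lemma \cite[\S18.1]{KH} gives an orbit with itinerary $s$. Thus $f$ is conjugate to $\Sigma_n$ on $\ch=\iota^{-1}(\Sigma_n)$. The set $\ch$ contains every orbit that stays close enough to $X$. So it contains $\cm_{I'}$ for a neighbourhood $I'$ of $I$, and in particular it is infinite.

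Finally, let $c$ be as in Lemma \ref{Lhyp} and fix $L>16\Lambda/c$. If the $U_i$ are close enough to $X$, then $\cq_z(\zeta)\ge\frac c{4L}\|\zeta\|_2^2$ for every $z\in Y$ and every $\zeta$ supported on fewer than $2L$ consecutive indices. Sum \eqref{Eloc} over all the shifts of $\chi^L$. For finitely supported $\xi\ne0$, since $\|\chi^L\|_2^2\ge L/2$, we get
$$\|\chi^L\|_2^2\,\cq_z(\xi)\ge\Big(\frac c{4L}\|\chi^L\|_2^2-\frac{2\Lambda}L\Big)\|\xi\|_2^2>0.$$
So the orbits of $\ch$ have no conjugate points.\qed

\section{Proof of Theorem \ref{TC1} and Corollary \ref{CC1}}
The corollary follows from the theorem for $I=[-m,m]$, $m\geq 1$, and from Proposition \ref{Phs}. Openness in the theorem is part of Lemma \ref{Lhyp}. We prove density.

\subsection{A perturbation whose concave part is not visited}
Given $\eta>0$ and $R\ge1$, put $\delta=\eta/R$ and $\tau=1/(72R)$. Choose a smooth function $\psi:\T\to[0,1]$ that equals $1$ on $[-\tau,\tau]$, is supported in $(-2\tau,2\tau)$ and has integral $3\tau$. The function $\delta-24\eta\psi$ has mean zero, so it equals $v''$ for some $v\in C^\infty(\T)$. Put $V_j(x)=j^{-2}v(jx)$.

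Let $h\in\ct^1$. Let $\Theta$ be a smooth function on $\R^2/\Z(1,1)$, with values in $[0,1]$ and bounded derivatives, that is identically $0$ or identically $1$ near each point of $\cm_I(h)$. Put
$$h_j(x,x')=h(x,x')+\Theta(x,x')V_j(x).$$
Then $h_j\to h$ in the $C^1$ norm, $h_j\in\ct^1$ for large $j$, and the second derivatives of $h_j-h$ are bounded by $24\eta+o(1)$.

\begin{lemma}\label{Lavoid}
Suppose that $x^j\in\cm_I(h_j)$ converges, along a subsequence, to an $(\eta,R)$-soft point $x\in\cm_I(h)$ with $\Theta(x_0,x_1)=1$. Then $jx^j_0\notin(-2\tau,2\tau)+\Z$ for large $j$ in this subsequence. In particular $V_j''(x^j_0)=\delta$.
\end{lemma}

\begin{proof}
Let $\zeta$ be given by the softness of $x$, and put $t=4\tau/j$. Let $W$ be the action of $h_j$ on $[-R-1,R+1]$. By minimality,
$$\Delta=W(x^j+t\zeta)+W(x^j-t\zeta)-2W(x^j)\ge0.$$
The contribution of $h$ to $\Delta$ is $t^2(\cq_x(\zeta)+o(1))$. The function $\Theta$ is constant near each $(x_n,x_{n+1})$, and $V_j''\le\delta$. So the index $n$ contributes at most $\delta t^2\zeta_n^2$ through $V_j$.

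Suppose that $jx_0^j\in(-2\tau,2\tau)+\Z$. Then the index $0$ contributes
$$\int_{-t}^t(t-|r|)V_j''(x_0^j+r)\,dr\le\delta t^2-24\eta\cdot\frac\tau j\cdot\frac{2\tau}j=(\delta-3\eta)t^2.$$
Hence $\Delta\le t^2(\eta+\delta R-3\eta+o(1))$, which is negative for large $j$.
\end{proof}

\subsection{Removing the arcs}
Fix $\eps$. Suppose that $h_j\to h$ uniformly and that $x^j(\cdot)$ is an $\eps$-arc of $\cm_I(h_j)$. By Helly's selection theorem, a subsequence converges to an $\eps$-arc $x(\cdot)$ of $\cm_I(h)$. So the set $O_\eps$ of those $h\in\ct^1$ for which $\cm_I(h)$ has no $\eps$-arc is open.

It is also dense. Given $h$ and $\eta$, take $R$ from Lemma \ref{Larc}, and define $h_j$ with $\Theta=1$. Suppose that infinitely many $\cm_I(h_j)$ contain an $\eps$-arc. Take a limit arc, and let $s$ be given by Lemma \ref{Larc} for this arc. Choose $s_j\in\frac1j\Z$ with $s_j\to s$. By monotonicity and continuity at $s$, we have $x^j(s_j)\to x(s)$. This contradicts Lemma \ref{Lavoid}. So $h_j\in O_\eps$ for large $j$, and $\eta$ is arbitrary.

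By Baire's theorem and Lemma \ref{Larc}(2), $\cm_I(h)$ is totally disconnected for a dense set of $h$.

\subsection{Removing the bounded Jacobi fields}
Take such an $h$, and $\eta>0$. Choose $L>2\Lambda/\eta$ and $R=2L+1$. By \eqref{Etent}, the compact set $\cb$ consists of $(\eta,R)$-soft points. Hence there is an open and closed subset $U$ of $\cm_I(h)$ that contains $\cb$ and consists of $(\eta,R)$-soft points. Take $\Theta=1$ near $U$ and $\Theta=0$ near $\cm_I(h)\setminus U$. We claim that $\cm_I(h_j)$ is hyperbolic for large $j$, which will end the proof.

Otherwise, along a subsequence, there are $x^j\in\cm_I(h_j)$ with Jacobi fields $\xi^j$ for $h_j$ such that $\xi^j_0=\|\xi^j\|_\infty=1$. We may assume that $x^j\to x\in\cm_I(h)$ and $\xi^j\to\xi$. Put $\Theta_n=\Theta(x_n,x_{n+1})\in\{0,1\}$. Lemma \ref{Lavoid}, applied to the shifts of $x^j$, shows that
$$(H_x\xi)_n+\delta\Theta_n\xi_n=0\quad\text{for all }n.$$
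By \eqref{Eloc}, for every $l\geq1$,
$$\cq_x(\chi^l\xi)+\delta\sum_n\Theta_n(\chi^l_n\xi_n)^2\le2\Lambda/l.$$
Since $\cq_x\ge0$, letting $l\to\infty$ gives $\Theta_n\xi_n=0$ for all $n$. So $\xi$ is a Jacobi field for $h$, and $x\in\cb\subset U$. But then $\Theta_0\xi_0=1$, a contradiction.\qed

\section{Proof of Theorems \ref{TCk} and \ref{Tfam}}

\subsection{Codes}
After a rotation of $\T$, we assume that $0\in G$. We say that a set {\em misses} $G$ if its projection does. The {\em code} of a sequence $x$ is $(\lfloor x_n\rfloor)_{n\in\Z}$. When $\cm_\omega(h)$ misses $G$, we say that $\omega$ is {\em regular} for $h$ if $\cm_\omega(h)$ is hyperbolic and if distinct minimizing sequences with rotation number $\omega$ have distinct codes.

For two sequences $u,v$, put $H^{u,v}=\int_0^1H_{u+s(v-u)}\,ds$, so that
$$\mathcal E(v)-\mathcal E(u)=H^{u,v}(v-u).$$

\begin{lemma}\label{Lreg}
Regularity is an open condition on $(h,\omega)$. A regular irrational number is not exceptional.
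\end{lemma}

\begin{proof}
Let $\omega$ be regular for $h$, and let $(h_j,\omega_j)\to(h,\omega)$. For large $j$, the set $\cm_{\omega_j}(h_j)$ misses $G$ and is hyperbolic. Suppose that it contains $x^j\ne y^j$ with the same code. Shift them so that $|y^j_0-x^j_0|\ge\frac12\|y^j-x^j\|_\infty$, and pass to a subsequence. If $\|y^j-x^j\|_\infty$ does not tend to $0$, we obtain in the limit two distinct sequences of $\cm_\omega(h)$ with the same code. If it tends to $0$, the normalized differences converge to a non-zero bounded Jacobi field. Both cases are excluded.

Let now $\omega$ be irrational. Let $\theta:\R\to\R$ be the lift of the monotone semi-conjugacy that collapses the gaps of the minimal set, normalized by $\theta(0)=0$. For $x\in\cm_\omega$ we have $\theta(x_n)=\theta(x_0)+n\omega$, and $\lfloor x_n\rfloor=\lfloor\theta(x_n)\rfloor$ unless $\theta(x_n)\in\Z$. So $\theta(x_0)$ determines the code if $\theta(x_0)\notin\Z+\omega\Z$, and leaves at most two possibilities otherwise. If $\omega$ is regular, the gaps of the minimal set therefore form one orbit and contain no point of $\pi_1(\cm_\omega)$.
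\end{proof}

We now consider the family of Theorem \ref{Tfam}. After rescaling $t$, we have $V'\ge1$ outside $G$. The set of $(t,\omega)$ such that $\cm_\omega(h_t)$ misses $G$ is open. So it is a countable union of compact rectangles $T\times\Omega$, each of which has a neighbourhood of the form
$$T^*\times\Omega^*=(T+[-\delta_*,\delta_*])\times(\Omega+[-\delta_*,\delta_*])$$
inside this open set. We fix such a rectangle. In this section all minimizing sequences have parameter in $T^*$ and rotation number in $\Omega^*$. We take $\Lambda$ large enough to bound the second and third derivatives of $h_t$, $t\in T^*$, on the band associated with $\Omega^*$.

\subsection{A comparison lemma}
\begin{lemma}\label{Lcomp}
Let $x$ be minimizing for $h_t$ and let $y$ be minimizing for $h_{t+\delta}$, where $\delta>0$. Suppose that their codes agree on $[-m,m]$, with $m\geq1$, and that
$$\sum_{|n|\le m}(x_n-y_n)^+<\frac{\delta m^2}{16\Lambda}.$$
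Then $x_0\le y_0$. The displayed inequality always holds if $m>48\Lambda/\delta$.
\end{lemma}

\begin{proof}
Put $d_n=(x_n-y_n)^+$. Then $d_n<1$ for $|n|\le m$, which gives the last assertion. Put $\sigma_l=\sum_{|n|\le l}d_n$, $e_0=d_0$ and $e_l=d_l+d_{-l}$ for $l\geq1$.

Fix $0\le l<m$. Exchange $x_n$ and $y_n$ at all the indices $|n|\le l$ where $d_n>0$. By minimality, the sum of the two actions does not decrease. We estimate its change.

At an exchanged index, the segment $[y_n,x_n]$ misses $G+\Z$. So the terms in $V$ change by $-\delta(V(x_n)-V(y_n))\le-\delta d_n$. The terms in $h$ for a pair $(n,n+1)$ change only if exactly one of the two indices is exchanged. In that case they change by
$$\int_{y_n}^{x_n}\int_{y_{n+1}}^{x_{n+1}}(-\partial_1\partial_2h)\le\Lambda d_nd_{n+1}.$$
The right-hand side vanishes unless the other index is $\pm(l+1)$. With $\eps=\delta/\Lambda$, we obtain
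$$\eps\sigma_l\le d_ld_{l+1}+d_{-l}d_{-l-1}\le e_le_{l+1}.$$

Suppose that $d_0>0$. The case $l=0$ gives $\sigma_1\ge\eps$. For $1\le l\le m-2$,
$$\sigma_{l+2}-\sigma_l=e_{l+1}+e_{l+2}\ge2\sqrt{\eps\sigma_{l+1}}\ge2\sqrt{\eps\sigma_l}.$$
As $\sigma_l\geq\eps$, this implies $\sqrt{\sigma_{l+2}}\ge\sqrt{\sigma_l}+\frac12\sqrt\eps$. Hence $\sqrt{\sigma_m}\ge\frac m4\sqrt\eps$, contrary to the hypothesis.
\end{proof}

\subsection{The main estimate}
A {\em Farey interval of order $N$} is a closed interval $J=[p/q,p'/q']$ between two consecutive reduced fractions with denominators at most $N$. Its length is $1/(qq')\in[N^{-2},N^{-1}]$. Its mediant $r=P/Q=(p+p')/(q+q')$ is reduced, and $N<Q\le2N$.

\begin{proposition}\label{Pmain}
For every large $N$ and every Farey interval $J$ of order $N$ that meets $\Omega$, there is a Borel set $Z_J\subset T$ of measure at most $20(\log N)^3/N$, with the following property. If $t\in T$ and if $\omega\in\Omega$ is not regular for $h_t$, then $t\in Z_J$ for some Farey interval $J$ of order $N$ that contains $\omega$.
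\end{proposition}

\begin{proof}
We take $N>1/\delta_*$, so that these intervals lie in $\Omega^*$. Put $K=N^2/(\log N)^3$.

{\em Step 1: the codes are locally periodic.} Let $x$ be minimizing with rotation number $\omega\in\Omega$. By (b), there is a Farey interval $J\ni\omega$ of order $N$, with mediant $r$, such that for $1\le m\le N$ and all $n,p$,
$$x_{n+m}\ge x_n+p\ \text{ if }\ p/m<r,\qquad x_{n+m}\le x_n+p\ \text{ if }\ p/m>r.$$
When $\omega$ is a common end of two Farey intervals, the sign in (b) tells which one to take. Since $mr\notin\Z$, we get $|\lfloor x_{n+m}\rfloor-\lfloor x_n\rfloor-mr|<1$.

On any $N+1$ consecutive indices, $\lfloor x_n\rfloor-nr$ thus has oscillation less than $1$. If $\theta$ is its maximum on these indices, then $\lfloor x_n\rfloor=\lfloor\theta+nr\rfloor$ there. As $\theta\in\frac1Q\Z=\Z+r\Z$, the code of $x$ agrees on these indices with a translate of $(\lfloor nr\rfloor)_n$.

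For a periodic minimizing sequence with rotation number $r$, the same argument applies on all of $\Z$. So for each $t\in T^*$ we can choose a sequence $z(t)$, minimizing for $h_t$, with $z_{n+Q}(t)=z_n(t)+P$ and $\lfloor z_n(t)\rfloor=\lfloor nr\rfloor$.

{\em Step 2: the set $Z_J$.} By Lemma \ref{Lcomp} with large $m$, each $z_n(t)$ is non-decreasing in $t$. So $F(t)=\sum_{n=0}^{Q-1}z_n(t)$ is non-decreasing, and it increases by at most $Q$ on $T^*$. Consider the $t\in T$ for which the property
\begin{equation}\label{Espeed}
F(t+\delta)-F(t-\delta)\le K\delta\qquad\text{for all }0<\delta\le\delta_*
\end{equation}
fails. By the Vitali covering lemma, they form a set of outer measure at most $10Q/K\le20(\log N)^3/N$. Let $Z_J$ be a Borel hull of this set.

Now fix $t\in T$ and $\omega\in\Omega$ such that $t\notin Z_J$ for all $J\ni\omega$. Let $x\in\cm_\omega(h_t)$, and let $J$ be given by Step 1.

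{\em Step 3: trapping $x$.} Replace the family $z(\cdot)$ by a translate whose code agrees with that of $x$ for $|n|\le n_0=\lfloor N/2\rfloor$. This does not affect \eqref{Espeed}. Consider the property
$$\mathcal P(\delta,l):\qquad z_n(t-\delta)\le x_n\le z_n(t+\delta)\quad\text{for }|n|\le l.$$
By Lemma \ref{Lcomp}, $\mathcal P(\delta_*,n_0-m_0)$ holds for a fixed integer $m_0>48\Lambda/\delta_*$.

Let $m$ be the least integer with $m^2>32\Lambda K$. For large $N$ we have $2m+1\le Q$. Assume $\mathcal P(\delta,l)$ with $\delta\le\delta_*$ and $l\le n_0$. For $|n|\le l-m$, monotonicity and \eqref{Espeed} give
$$\sum_{|i-n|\le m}\big(x_i-z_i(t+\tfrac\delta2)\big)^+\le F(t+\delta)-F(t-\delta)\le K\delta<\frac{(\delta/2)m^2}{16\Lambda}.$$
The same bound holds for the sum of the $(z_i(t-\frac\delta2)-x_i)^+$. So Lemma \ref{Lcomp} gives $\mathcal P(\delta/2,l-m)$.

We repeat this $\lceil5\log_2N\rceil$ times. The total loss on $l$ is $O(N/\sqrt{\log N})$. For large $N$, we thus obtain $\mathcal P(\delta,L+1)$ with $L=2\lfloor N/8\rfloor$ and $0<\delta\le\delta_*N^{-5}$.

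{\em Step 4: positivity on windows.} Let $y\in\cm_\omega(h_t)$ have the same code as $x$; the case $y=x$ is allowed. Step 3 also applies to $y$. Put $z^\pm=z(t\pm\delta)$ and $\varphi=z^+-z^-$, so that $0\le\varphi\le K\delta$. For the function $h_t$ we have $\mathcal E(z^\pm)_n=\pm\delta V'(z^\pm_n)$. Hence $(H^{z^-,z^+}\varphi)_n\ge2\delta$.

In the rows $|n|\le L$, the entries of $H=H^{x,y}$ and of $H^{z^-,z^+}$ differ by $O(K\delta)$. Since $K^2\delta\to0$, we obtain for large $N$ and $|n|\le L$
$$(H\varphi)_n\ge2\delta-O(K^2\delta^2)\ge\delta\ge\varphi_n/K.$$
In particular $\varphi_n>0$, because $\varphi_n=0$ would give $(H\varphi)_n\le0$. If $\zeta$ is supported in $[-L,L]$, write $\zeta=\chi\varphi$. Then \eqref{Eloc} gives
\begin{equation}\label{Epos}
\langle H\zeta,\zeta\rangle\ge\|\zeta\|_2^2/K.
\end{equation}
Steps 3 and 4 can be centred at any index $j$. So \eqref{Epos} holds whenever $\zeta$ is supported in some interval $[j-L,j+L]$.

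{\em Step 5: conclusion.} Let $\xi$ be bounded with $H\xi=0$, and put $\mu=\sup_j\sum_{|n-j|\le L/2}\xi_n^2$. Apply \eqref{Epos} and \eqref{Eloc} to $\zeta_n=\chi^L_{n-j}\xi_n$. This gives
$$\frac1{4K}\sum_{|n-j|\le L/2}\xi_n^2\le\frac\Lambda{L^2}\sum_{|n-j|\le L}\xi_n^2\le\frac{2\Lambda\mu}{L^2}.$$
For large $N$ we have $L^2>8\Lambda K$, so $\mu=0$. With $y=x$, this shows that $x$ has no non-zero bounded Jacobi field. With $\xi=y-x$, it shows that $y=x$. Hence $\omega$ is regular. All the conditions imposed on $N$ depend only on $\Lambda$ and $\delta_*$.
\end{proof}

\subsection{Proof of Theorem \ref{Tfam}}
For $t\in T$, let $Y_t$ be the set of those $\omega\in\Omega$ that are not regular for $h_t$. By Lemma \ref{Lreg}, it is enough to study $Y_t$. Only Farey intervals that meet $\Omega$ are considered below.

Let $1/2<s<1$. There are $O(N^2)$ intervals $J$ of order $N$, and their total length is bounded. So $\sum|J|^s=O(N^{2-2s})$ by H\"older's inequality. Hence
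$$\int_T\sum_{J:\,t\in Z_J}|J|^s\,dt=O\big(N^{1-2s}(\log N)^3\big).$$
This is summable over $N=2^i$, so for almost every $t$ the integrand tends to $0$ along this sequence. The intervals $J$ with $t\in Z_J$ cover $Y_t$. Therefore $\dim_HY_t\le1/2$ for almost every $t$.

Next take $\dim_HE<s<1/2$. Cover $E$ by intervals of small lengths $r_i$, with $\sum r_i^s$ as small as we wish. The $i$-th interval meets at most three Farey intervals of order $N_i=\lfloor r_i^{-1/2}\rfloor$. So the set of $t$ such that $Y_t\cap E\ne\emptyset$ has outer measure at most $\sum60(\log N_i)^3/N_i=O(\sum r_i^s)$. It is thus a null set.

Finally, fix $\eps>0$. For a reduced fraction $p/q$, put $N=\lceil q^{2+\eps}\rceil$. Consider the two Farey intervals of order $N$ that end at $p/q$. They have length at least $1/(qN)$. For each $q$ only $O(q)$ values of $p$ are relevant, and $\sum_q q(\log q)^3q^{-2-\eps}<\infty$. By the Borel-Cantelli lemma, almost every $t$ lies in only finitely many of the corresponding sets $Z_J$. For such a $t$, every $\omega\in Y_t$ satisfies $|\omega-p/q|\ge\frac12q^{-3-\eps}$ when $q$ is large.\qed

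\subsection{Proof of Theorem \ref{TCk}}
Write $E=\bigcup E_i$ with $E_i$ compact. Let $\Omega$ be a compact interval and $G$ a closed arc, both with rational ends. Let $O$ be the open set of those $h\in\ct^k$ for which $\cm_\Omega(h)$ misses $G$. For $h\in O$, let $Y(h)$ be the set of non-regular $\omega\in\Omega$. By Lemma \ref{Lreg}, it is compact and upper semi-continuous in $h$.

Fix $i$ and rational numbers $s>1/2$ and $\eps>0$. Consider the $h\in O$ such that $Y(h)$ misses $E_i$ and is covered by finitely many open intervals $I_l$ with $\sum|I_l|^s<\eps$. They form an open set. This set is dense in $O$, by the previous subsection applied to $h-tV$ with $V$ smooth and $t$ small. Adding the interior of $\ct^k\setminus O$, we obtain an open and dense subset of $\ct^k$.

Let $h$ belong to the intersection of these countably many sets. If $\omega$ is exceptional for $h$, then $\cm_\omega(h)$ misses an arc. So there are $\Omega\ni\omega$ and $G$ such that $h\in O$, and then $\omega\in Y(h)$. Each of these countably many sets $Y(h)$ has dimension at most $1/2$ and misses $E$. The last assertion of the theorem follows from Proposition \ref{Phs}.\qed

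\section{Proof of Theorem \ref{Tex}}
Let $q_k$ be the denominators of the convergents of $\omega$, so that $\log q_k=O(k\log k)$. Let $\psi:\T\to\R$ be equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$. For $\beta\in\T$, define $S_n(\beta)$ for all $n\in\Z$ by $S_0=0$ and $S_{n+1}-S_n=\psi(\beta+n\omega)$. The following lemma is proved in Appendix \ref{App}.

\begin{lemma}\label{Lsums}
There are $c,C,k_0>0$ such that the following holds for all $\beta$ and all $k\ge k_0$. Put $s_k=\max_{|n|\le q_{k+2}}S_n(\beta)$. Then $0\le s_{k+1}-s_k\le Ck$. Moreover, every integer interval of length $q_{k-1}$ in $[-q_{k+2},q_{k+2}]$ contains an index where $S_n(\beta)\ge s_k-Ck$ and an index where $S_n(\beta)\le s_k-ck^2$.
\end{lemma}

We enlarge $k_0$ when necessary.

\subsection{The lengths of the gaps}
The points $\beta_i=1/i\in\T$, $i\ge1$, lie on distinct orbits of the rotation by $\omega$. Fix $i$, and put $\varphi^\pm_n=\exp S_n(\beta_i\pm0)$, using one-sided limits. The ratio of these two sequences lies in $[e^{-2},e^2]$. Put $\Psi(\theta)=e^{\psi(\theta)}+e^{-\psi(\theta-\omega)}-2$ and $\Psi_n^\pm=\Psi(\beta_i+n\omega\pm0)$. Then
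$$\varphi_{n+1}^\pm+\varphi_{n-1}^\pm=(2+\Psi_n^\pm)\varphi_n^\pm .$$
The step function $\Psi$ is discontinuous only at $\beta_i+n\omega$ with $i\in\{1,2\}$ and $n\in\{0,1\}$.

By Lemma \ref{Lsums} for $\beta_i$, we can choose $\tau_{k}$ and $-\tau_{-k}$ in $[q_k-q_{k-1},q_k]$ with $S_{\tau_{\pm k}}\ge s_k-Ck$. Between $\tau_k$ and $\tau_{k+1}$, and between $\tau_{-k-1}$ and $\tau_{-k}$, there is an index where $S_n\le s_k-ck^2$.

Let $k\ge k_0+i$ and let $\varphi=\varphi^\pm$. Define $\chi$ to be $1$ on $[\tau_{-k},\tau_k]$ and $0$ outside $(\tau_{-k-1},\tau_{k+1})$. On each of the two remaining intervals, we require that $\varphi_n\varphi_{n+1}(\chi_{n+1}-\chi_n)$ be constant. The modulus of this constant is $(\sum1/(\varphi_n\varphi_{n+1}))^{-1}$, which is $O(e^{2s_k-2ck^2})$. The {\em layer} $(i,k,\pm)$ is the non-negative, finitely supported sequence
$$w_n=e^{-k^{3/2}-s_k}\varphi_n\chi_n.$$
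Its {\em defect} at $n$ is $w_{n+1}+w_{n-1}-(2+\Psi^\pm_n)w_n$, which equals
$$e^{-k^{3/2}-s_k}\varphi_n^{-1}\big(\varphi_n\varphi_{n+1}(\chi_{n+1}-\chi_n)-\varphi_{n-1}\varphi_n(\chi_n-\chi_{n-1})\big).$$
We deduce the following, uniformly in $i$.
\begin{enumerate}
\item[(i)] The defect vanishes except at $\tau_{\pm k}$ and $\tau_{\pm(k+1)}$, where it is $O(e^{-ck^2})$.
\item[(ii)] $\sum_nw_n\le\exp(-k^{3/2}+O(k\log k))$.
\item[(iii)] At the indices $\tau_{\pm k}$, the layers $(i,k+1,\pm)$ are at least $\ell_k=e^{-2k^{3/2}}$.
\end{enumerate}
By (ii), the sum of all the terms of all the layers is finite, and it is at most $1$ if $k_0$ is large. We multiply all the layers by one constant to make it $1$. Properties (i)--(iii) are preserved.

Following Denjoy, replace each point $\beta_i+n\omega$ by an interval $I_{i,n}$ whose length is the sum of the $n$-th terms of the layers $(i,k,\pm)$. This length is positive. We obtain a circle of length $1$ and a Cantor set $K\subset\T$ of measure zero, whose gaps are the $I_{i,n}$. The rotation induces an order preserving minimal homeomorphism $g$ of $K$ with rotation number $\omega$.

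Divide $I_{i,n}$ into consecutive segments, possibly degenerate, whose lengths are the $n$-th terms of the layers. From left to right, we put first the layers $(i,k,-)$ with $k$ decreasing, and then the layers $(i,k,+)$ with $k$ increasing. Thus the segments with large $k$ accumulate on the two ends of the gap.

\subsection{A non-smooth potential}
We lift everything to $\R$. Complete the graph of $g$ in each rectangle $I_{i,n}\times I_{i,n+1}$ by the broken line made of the vectors $(w_n,w_{n+1})$, taken in the above order. This gives a monotone curve $\Gamma\subset\R^2$, invariant under the translation by $(1,1)$. It is the graph of the subdifferential of a convex function $A$. Let $A^*$ be the Legendre transform of $A$, and put
$$V_0(x)=A(x)+A^*(x)-x^2.$$
We have $A(x+1)=A(x)+x+c_1$ for some constant $c_1$. Hence $A^*(x+1)=A^*(x)+x+1-c_1$, and $V_0$ is $1$-periodic. With $U(x)=A^*(x)-x^2/2$, we have
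$$h_0(x,x'):=\tfrac12(x'-x)^2+V_0(x)=\big[A(x)+A^*(x')-xx'\big]+U(x)-U(x').$$
The bracket is non-negative and vanishes on $\Gamma$. So the orbits of $g$ in $K$ are minimizing for $h_0$.

Consider the measure $V_0''$. The measures $A''$ and $(A^*)''$ have mass $1$ per period, and all of it is carried by the open gaps. So $V_0''$ vanishes on $K$. On the segment of $I_{i,n}$ associated with a layer $w$, the function $A'$ increases by $w_{n+1}$ and $(A^*)'$ increases by $w_{n-1}$. These increases are affine, or are jumps if $w_n=0$. So on this segment $V_0''$ is $\Psi_n^\pm\,dx$ plus a measure whose mass is the defect.

\subsection{Smoothing}
Consider a gap $I_{i,n}$ with $n=\tau_{\pm k}$ and $k\geq k_0+i$. There are at most $2k$ such gaps for each $k$. By (i) and (iii), on this gap $V_0=P+R$, where $P''$ is the constant $\Psi_n^+=\Psi_n^-$ and $R''$ is a measure of total variation $\epsilon=O(e^{-ck^2})$. The support of $R''$ is at distance at least $\ell=\ell_k$ from the ends of the gap.

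Convolve $R$ with an even smooth kernel of radius $\ell/4$. This changes $R$ by at most $\epsilon\ell$, and only at distance at least $3\ell/4$ from the ends. Then add a non-negative bump function that equals $\epsilon\ell$ on that region and vanishes within $\ell/2$ of the ends. We obtain a smooth function $V_1\ge V_0$ on the gap, equal to $V_0$ near its ends, such that for every $r$
$$\|V_1''-\Psi_n^\pm\|_{C^r}\le C_r\,\epsilon\,\ell^{-r-1}=O\big(e^{-ck^2+2(r+1)k^{3/2}}\big).$$
These bounds are summable over all the gaps considered.

In the four gaps that correspond to the discontinuities of $\Psi$, the function $V_0$ is quadratic near each end. There we take any smooth $V_1\ge V_0$ that equals $V_0$ near the ends. Everywhere else we put $V_1=V_0$.

The measure $V_1''$ vanishes on $K$, because the corrections have second derivatives of summable total variation. Hence $V_1''$ is the sum of a smooth function, which is locally constant outside the four special gaps, and of a series that converges in every $C^r$ norm. So $V_1\in C^\infty(\T)$. Add to $V_1$ a smooth non-negative function whose zero set is $K$. We obtain $V\in C^\infty(\T)$ with $V=V_0$ on $K$ and $V>V_0$ outside $K$.

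\subsection{Conclusion}
The orbits of $g$ in $K$ are minimizing for $h=\frac12(x'-x)^2+V(x)$, because $h\geq h_0$ with equality along them. Let $x\in\cm_\omega(h)$, and suppose that $x_0$ lies in a gap. Let $y$ be the orbit of the left end of this gap. By (c), $x_n-y_n\to0$ as $n\to\pm\infty$. The actions on $[-n,n]$ then satisfy
$$W_h(x)\le W_h(y)+o(1)=W_{h_0}(y)+o(1)\le W_{h_0}(x)+o(1).$$
This contradicts $V(x_0)>V_0(x_0)$. By (c) again, $\cm_\omega$ is a graph over $K$, on which $f$ acts as $g$. It is a minimal Cantor set with infinitely many orbits of gaps.

By (ii), $\sup_n|I_{i,n}|\to0$ as $i\to\infty$. So the two points of $\cm_\omega$ above the ends of $I_{i,0}$ have orbits that stay arbitrarily close for all times when $i$ is large. Hence no iterate of $f$ is expansive on $\cm_\omega$. Since a horseshoe is expansive, the theorem follows.\qed

\appendix
\section{On the Birkhoff sums of a step function}\label{App}
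We prove Lemma \ref{Lsums}. For $k\ge2$ we have $q_k=2kq_{k-1}+q_{k-2}$, and all the $q_k$ are odd. Put
$$B_k=\max\{S_n(\beta):\ \beta\in\T,\ 0\le n\le q_k\}.$$
Since $\psi(\theta+\frac12)=-\psi(\theta)$, this is also the maximum of $|S_n(\beta)|$. The Denjoy-Koksma inequality gives $|S_{q_k}|\le4$. Dividing $n\le q_{k+1}$ by $q_k$, we get
\begin{equation}\label{EB}
B_k\le B_{k+1}\le B_k+8(k+1).
\end{equation}

The functions $S_n$ with $0\le n\le q_k$ are constant between consecutive points of the set $\{-j\omega,\ \frac12-j\omega:\ 0\le j<q_k\}$. Write $\|\cdot\|$ for the distance to $\Z$. For $0<j<q_k$ we have $\|2j\omega\|\ge\|q_k\omega\|\ge1/(2q_{k+1})$. So these points are at least $1/(4q_{k+1})$ apart. Put $q=q_{k+2}>8q_{k+1}$. There are thus $n\le q_k$ and an open arc $D$ of length greater than $2/q$ on which $S_n=B_k$.

Any $q$ consecutive points of an orbit of the rotation meet $D$. Therefore, for every $\beta$,
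\begin{equation}\label{Eosc}
S_\cdot(\beta)\text{ has oscillation at least }B_k\text{ on every interval of length }q_{k+3}.
\end{equation}
Its oscillation on an interval of length $q_k$ is at most $B_k$, by definition.

Next, choose $\beta\in D$ with $q\beta\equiv\frac14$ modulo $1$. Let $p/q$ be the convergent with denominator $q$, and let $m=\lfloor(k+3)/4\rfloor$. For $1\le j\le mq$, we have $|j\omega-jp/q|\le m/q_{k+3}\le1/(8q)$. On the other hand, $\beta-jp/q$ is at distance at least $1/(4q)$ from $\frac12\Z$. Hence $\psi(\beta-j\omega)=\psi(\beta-jp/q)$.

As $q$ is odd, $(q+1)/2$ of the points $(l+\frac14)/q$, $0\le l<q$, lie in $[0,\frac12)$. So the sum of $\psi(\beta-jp/q)$ over $q$ consecutive values of $j$ is $1$. It follows that $S_{mq+n}(\beta-mq\omega)=m+B_k$, with $mq+n\le q_{k+3}$. Thus $B_{k+3}\ge B_k+m$, and $B_k\ge2ck^2$ for some $c>0$ and all large $k$.

Now let $\beta$ be arbitrary. By \eqref{EB}, the oscillation of $S_\cdot(\beta)$ on $[-q_{k+2},q_{k+2}]$ is at most $B_{k+3}=B_k+O(k)$. By \eqref{Eosc}, its oscillation on a subinterval of length $q_{k-1}$ is at least $B_{k-4}=B_k-O(k)$. On this subinterval, the maximum is therefore at least $s_k-O(k)$, and the minimum is at most $s_k-B_k+O(k)\le s_k-ck^2$. The assertion on the maximum, applied at rank $k+1$ to a subinterval of $[-q_{k+2},q_{k+2}]$, gives $s_{k+1}-s_k=O(k)$.\qed

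\end{document}
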